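\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\mean}{\operatorname{mean}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Second Main Theorem for generic hypersurfaces]{\bf A Second Main Theorem
for Entire Curves Intersecting Generic Hypersurfaces in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nevanlinna theory, Second Main Theorem, truncation at level one,
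entire curves, Brody lemma, coarea formula}

\begin{abstract}
For almost every hypersurface $D\subset\P^n$ of degree $d$ and every nonconstant
entire curve $f$ not contained in $D$, we prove
\[
\big(d-2n-C(nd)^{1/3}\log d\big)\,T_f(r)\le N_f^{[1]}(r,D)+o\big(T_f(r)\big)
\quad\parallel,
\]
where $C$ is an absolute constant. Because of lines, no coefficient larger than
$d-2n$ is possible. The estimate is nontrivial from degree $(2+o(1))n$ on, and it
has analogues for configurations with any number of components, such as unions
of quadrics. This carries the Second Main Theorem for three generic conics, whose
sharp form is now known on all surfaces, to arbitrary dimension. The main new
tool is a Brody-type lemma that preserves a bound for the truncated counting
function.
\end{abstract}
\maketitle

\section{\bf Introduction}

\subsection{Motivation}
Let $D=D_1+\dots+D_q\subset\P^n$, $n\ge2$, be a union of hypersurfaces of degrees
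$d_1,\dots,d_q$, and put $d=\sum d_j$. For an entire curve $f\colon\C\to\P^n$ not
contained in $D$, set
\[
T_f(r)=\int_1^r\frac{dt}{t}\int_{|z|<t}f^*\omega_{\rm FS},\qquad
N_f^{[1]}(r,D)=\int_1^r\#\{|z|<t: f(z)\in D\}\,\frac{dt}{t}.
\]
A point over a crossing is counted once, so
$N_f^{[1]}(r,D)\le\sum_jN_f^{[1]}(r,D_j)$. We are interested in estimates
\begin{equation}\label{SMT}
\kappa\,T_f(r)\le N_f^{[1]}(r,D)+o\big(T_f(r)\big)\quad\parallel,
\end{equation}
where $\parallel$ allows an exceptional set of radii of finite Lebesgue measure.
The conjecture of Griffiths, in its truncated form, predicts $\kappa=d-n-1$ when
$D$ has simple normal crossings and $f$ is algebraically nondegenerate.

For three generic conics, Hou, Huynh, Merker and Xie \cite{HHMX} used invariant
$2$-jets to reach the coefficient $1/5$, with the three counting functions
summed. Guo, Hou and Xie \cite{GHXsurf} then proved the conjecture on every
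surface, which raises this coefficient to the predicted value $3$. What remains
is dimension $n\ge3$.

Much less is known there. For hyperplanes, Cartan's theorem \cite{Cartan} is
truncated at level $n$, so passing to level one loses a factor $n$. Ru's theorem
\cite{Ru} needs $q\ge n+2$ and is not truncated. For a generic hypersurface,
Huynh, Vu and Xie \cite{HVX} obtained $\kappa=1$ when $d\ge15(5n+1)n^n$; see also
\cite{BD}. Guo, Hou and Xie \cite{GHXkob} showed that for large $n$ and
$d\ge2n+1$ the complement of almost every hypersurface is hyperbolic. A
hyperbolic embedding gives some $\kappa>0$ \cite{HeRu}, with no control of its
size. In \cite[\S1]{GHXsurf} the Second Main Theorem for hypersurfaces of low
degree in dimension $n\ge3$ is listed as an open problem. To our knowledge, no
estimate \eqref{SMT} with $\kappa/d\to1$ was known in these dimensions.

\subsection{Main Results}
``Almost every'' refers to Lebesgue measure on the space of equations.

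\begin{thm}[Second Main Theorem for a Hypersurface]\label{main}
There is an absolute constant $C$ with the following property. For all $n\ge2$
and $d\ge1$, for almost every hypersurface $D\subset\P^n$ of degree $d$, and for
every nonconstant entire curve $f$ not contained in $D$,
\[
\big(d-2n-C(nd)^{1/3}\log d\big)\,T_f(r)\le N_f^{[1]}(r,D)+o\big(T_f(r)\big)
\quad\parallel.
\]
\end{thm}

In particular \eqref{SMT} holds with $\kappa=1$ as soon as
$d\ge2n+C'n^{2/3}\log n$, for an absolute constant $C'$. No nondegeneracy of $f$
is assumed.

For several components, let $d_*$ be the largest value of $\sum_{j\in J}d_j$ over
the sets $J$ such that $\bigcap_{j\in J}D_j$ contains a nonconstant entire curve.
Thus $d_*=0$ if all components are hyperbolic.

\begin{thm}[Second Main Theorem for Configurations]\label{config}
There is an absolute constant $C$ such that, for all $n\ge2$, all
$(d_1,\dots,d_q)$ and almost every $D$ of this type, every nonconstant entire
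curve not contained in $D$ satisfies \eqref{SMT} with
\begin{itemize}
\item[(a)] $\kappa=d-2n-C(nqd)^{1/3}\log d$, if $d_*=0$;
\item[(b)] $\kappa=d-d_*-2n-C\sqrt{nd}\,\log d$, in all cases.
\end{itemize}
\end{thm}

For generic $D$ one has $d_*\le(n-1)\max d_j$. Hence, after enlarging $C$, part
(b) gives $\kappa=2q-C\sqrt{nq}\log q$ for $q\ge2$ generic quadrics, and
$\kappa=q-C\sqrt{nq}\log q$ for $q\ge2$ generic hyperplanes.

\begin{rmk}[The term $d-2n$ is optimal]
Let $d\ge2n$. Consider lines with two marked points, at each of which the contact
with $D$ is at least $n$. These are $2n$ conditions on $2n$ parameters. For a
union of $d$ general hyperplanes there is an isolated solution, so there is a
solution for a generic $D$ of any type. This line meets $D$ in at most $d-2n+2$
points. An entire curve in it that omits the two marked points has
$N_f^{[1]}(r,D)\le(d-2n)T_f(r)+O(1)$.
\end{rmk}

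\begin{rmk}[What is not proved]
We do not remove the error term in $\kappa$, and we do not reach the conjectured
$d-n-1$ for nondegenerate curves. The constant $C$ is not computed, and the
exceptional set of equations is only shown to be null. For $n=2$ our theorems are
weaker than \cite{GHXsurf}; for three conics they say nothing.
\end{rmk}

\subsection{Two Key Theorems}
Apart from classical facts, we use the following two results.

\begin{thm}[Chen \cite{Chen}; see also \cite{PR}]\label{chen}
Let $D\subset\P^n$ be very general of type $(d_1,\dots,d_q)$. Let
$\Gamma\not\subset D$ be an irreducible curve whose normalization has genus
$g_\Gamma$ and has $s_\Gamma$ distinct points over $D$. Then
$2g_\Gamma-2+s_\Gamma\ge(d-2n)\deg\Gamma$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{GHXkob}}, \cite{Brotbek}]\label{hyp}
There is $n_0$ such that, for $n\ge n_0$ and $d\ge2n-2$, almost every
hypersurface of degree $d$ in $\P^n$ is hyperbolic. For each fixed $n$, a general
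hypersurface of sufficiently large degree is hyperbolic.
\end{thm}

So almost every hypersurface of degree at least $2n+C$ is hyperbolic, for an
absolute $C$. Hence Theorem~\ref{main} is the case $q=1$ of
Theorem~\ref{config}(a). This is our only use of Theorem~\ref{hyp}.

\subsection{Roadmap}
The model is the variational method of Clemens, Ein and Voisin
\cite{Clemens,Ein,Voisin}. An algebraic curve of degree $h$ that deforms with $D$
carries a moving space $W$ of linear forms on the space of equations. A
determinant gives $\deg W\le(n+1)h+2g_\Gamma-2+s_\Gamma$. Since $W$ contains the
evaluation forms, a Wronskian gives $\deg W\ge(d-n+1)h$. Together these are
Theorem~\ref{chen}.

An entire curve need not deform with $D$. Guo, Hou and Xie \cite{GHXkob} found
that the coarea formula still gives first variations of polynomial discs in most
directions, for almost every equation. We take from their work this idea, the
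truncated plurisubharmonic weight, the auxiliary matrix directions and the
Wronskian bound. To count intersections we need three further steps.

\smallskip\noindent\textbf{Localization.}
We prove a version of Brody's lemma \cite{Brody} that keeps an upper bound for
$N^{[1]}/T$ in the limit. Duval's theorem \cite{Duval} localizes area in a
similar spirit.

\smallskip\noindent\textbf{Exact tangencies.}
Multiple intersections are imposed as exact algebraic conditions on polynomial
discs, and we bound the degree of the resulting variety.

\smallskip\noindent\textbf{Extremality.}
The lost directions are most harmful near algebraic curves. We start from discs
with almost the least possible ratio $N^{[1]}/T$. Then a small multiple of the
height of $W$ can be localized together with $N^{[1]}$, and the limit lies in no
algebraic curve.

\subsection{Structure of the article}
Section~\ref{s2} reduces \eqref{SMT} to an inequality on discs.
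Sections~\ref{s3}, \ref{s4} and~\ref{s5} treat the localization, the variation of
the equations and the Wronskian bound. Section~\ref{s6} proves
Theorem~\ref{config}.

\section{\bf Preliminaries}\label{s2}

\subsection{Notation}
Write $\D_r=\{|z|<r\}$ and $\D=\D_1$, and let $\mean_r$ be the mean over $|z|=r$.
We normalize $dd^c\log|z|=\delta_0$. For a map $f=[x]$ to a projective space, let
$\mu_f=dd^c\log\|x\|$ be its area measure; a line has area $1$. Grassmannians
carry the Pl\"ucker embedding. Let $\mathfrak n_f$ be the counting measure of the
set $f^{-1}(D)$. On discs we use
\[
\sN(r,\sigma)=\int\log^+\frac r{|z|}\,d\sigma,\qquad
\sT_f(r)=\sN(r,\mu_f),\qquad \sN_f(r)=\sN(r,\mathfrak n_f).
\]
Jensen's formula reads $\sN(r,dd^cu)=\mean_ru-u(0)$. We write $m$ for hyperbolic
area on $\D$, and $\varphi_z$ for the involution of $\D$ exchanging $0$ and $z$.
The Green potential of $\sigma$ is
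$G\sigma(z)=\int_\D\log(1/|\varphi_z|)\,d\sigma$.

Two standard compactness facts will be used.
\begin{itemize}
\item[(C1)] Maps of area at most $1/2$ form a normal family. Indeed, a
nonconstant entire curve has area at least $1$, and Brody's lemma applies.
\item[(C2)] If maps $f_\nu$ have locally bounded area, a subsequence converges to
a holomorphic map $g$ off a discrete set of \emph{bubble points} $p$, and
$\mu_{f_\nu}\to\mu_g+\sum a_p\delta_p$ with integers $a_p\ge1$. Indeed, on a small
disc take lifts $x_\nu$ such that $\log\|x_\nu\|$ is the logarithmic potential of
$\mu_{f_\nu}$. They subconverge to a nonzero tuple, whose common zeros are the
bubble points.
\end{itemize}

Let $V_e$ be the space of forms of degree $e$ on $\C^{n+1}$, and put
$V=\bigoplus_jV_{d_j}$. The divisor $D$ is defined by $F=(F_j)\in V$. For
$I\subset\{1,\dots,q\}$ put $D_I=\sum_{j\in I}D_j$ and $d_I=\sum_{j\in I}d_j$. We
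always assume that no $n+1$ components meet and that every $D_I$ satisfies
Theorem~\ref{chen}. This excludes a null set of $F$.

\begin{lem}\label{curves}
If a nonconstant entire curve $g\not\subset D_I$ lies in an algebraic curve, then
$(d_I-2n)T_g(r)\le N_g^{[1]}(r,D_I)+o(T_g(r))\ \parallel$.
\end{lem}

\begin{proof}
Lift $g$ to the normalization. Combine Theorem~\ref{chen} with the Second Main
Theorem for curves if $g$ is transcendental, and with the Riemann--Hurwitz formula
if $g$ is rational.
\end{proof}

\subsection{An Inequality on Discs}
Let $\kappa^*$ be the supremum of the numbers $\kappa\ge0$ with the following
property: for every $\varepsilon>0$ there is $C_\varepsilon$ such that all
holomorphic maps $f\colon\D\to\P^n$ not contained in $D$ satisfy
\begin{equation}\label{L}
\kappa\,\sT_f(1/2)\le\sN_f(1/2)+\varepsilon\,\sT_f(1)+C_\varepsilon .
\end{equation}

\begin{pro}\label{global}
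Every transcendental entire curve not contained in $D$ satisfies \eqref{SMT} for
each finite $\kappa\in[0,\kappa^*]$.
\end{pro}

\begin{proof}
Property \eqref{L} holds for such $\kappa$, since $\sT_f(1/2)\le\sT_f(1)$. Put
$g_t(w)=\log^+(t/|w|)$, $k_a(z,w)=g_a(\varphi_z(w))$ and $c_a=\int g_a\,dm$. Fix
$t<1$. The function
\[
S_a(w)=c_a^{-1}\int k_a(z,w)g_t(z)\,dm(z)
\]
is the average of $\mean_b(g_t\circ\varphi_w)$ against a probability measure
$p_a(db)$ on $(0,a)$. We have $\mean_b(g_1\circ\varphi_w)=g_1(w)-g_b(w)$, and
$g_1-g_t$ is nonnegative and superharmonic. Therefore
\[
g_t\le S_a+\int g_b\,p_a(db)\le g_1 .
\]
Let $f$ be defined on $\D$. Apply \eqref{L} to $f(\varphi_z(\cdot/2))$ and
integrate against $c_{1/4}^{-1}g_t(z)\,dm(z)$. Apply it also to $f(2b\,\cdot)$ and
integrate against $p_{1/4}(db)$. Add the results and rename $\varepsilon$. We get
\[
\kappa\,\sT_f(t)\le\sN_f(1)+\varepsilon\,\sT_f(1)+C_\varepsilon\log\frac2{1-t}.
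\]

Now let $f$ be entire and $2\le r<R$. Use this inequality on $\D_R$ with center
$z_0$, $|z_0|=1$. We may take $1-t\asymp(R-r)/R$ so that the corresponding subdisc
contains $\D_r$. The mean over $z_0$ of the Green function of $\D_R$ is
$\log(R/\max(1,|z|))$, and likewise for $\D_r$. Hence
\[
\kappa\,T_f(r)\le N^{[1]}_f(R,D)+\varepsilon\,T_f(R)
+C_\varepsilon\log\frac{2R}{R-r}.
\]
Put $A=T_f+N_f^{[1]}$ and $R=r+A(r)^{-2}$. By Borel's lemma, $A(R)\le A(r)+1$
outside a set of finite measure, which does not depend on $\varepsilon$. Since
$A=O(T_f)$ and $\log r=o(T_f(r))$, the result follows.
\end{proof}

\section{\bf Localization with Truncated Counting Functions}\label{s3}

\begin{defi}
A sequence $f_\nu=[x_\nu]\colon\D_{10}\to\P^n$, with $x_\nu$ nowhere zero, is
\emph{regular for $D$} if $H_\nu=\sT_{f_\nu}(1)\to\infty$, $\|x_\nu(0)\|=1$,
$\|x_\nu\|\le e^{1000H_\nu}$, and
\[
\|x_\nu'(0)\|+\|x_\nu(0)\wedge x_\nu'(0)\|^{-1}+\sum_j|F_j(x_\nu(0))|^{-1}
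\le e^{o(H_\nu)} .
\]
\end{defi}

In the next statement $D$ may be empty, and the maps $W_\nu$, $W$ are omitted if
$s=0$.

\begin{pro}[Localization Lemma]\label{loc}
Let $\kappa,s\ge0$ be rational and $\varepsilon>0$. Let $f_\nu\colon\D_2\to\P^n$
be holomorphic and not contained in $D$, and let $W_\nu$ be holomorphic maps from
$\D_2$ to a fixed projective space. Suppose that
\begin{equation}\label{viol}
\kappa\,\sT_{f_\nu}(1)-\sN_{f_\nu}(1)-s\,\sT_{W_\nu}(1)
\ge\varepsilon\,\sT_{f_\nu}(2)\longrightarrow\infty .
\end{equation}
Then there is a holomorphic map $(g,W)$ on $\C$, with $g$ nonconstant, which off a
discrete set is a limit of holomorphic reparametrizations of a subsequence of
$(f_\nu,W_\nu)$. With $I=\{j:g\not\subset D_j\}$, it satisfies
\begin{equation}\label{limit}
N_g^{[1]}(r,D_I)+s\,T_W(r)\le\kappa\,T_g(r)+2\log r+O(1).
\end{equation}
If $g$ is transcendental, there is also a sequence $f_\nu^*$, regular for $D_I$,
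with $\sN_{f^*_\nu}(1)\le(\kappa+o(1))\sT_{f^*_\nu}(1)$.
\end{pro}

The proof occupies the rest of this section. We pass to subsequences freely and
often omit $\nu$. Constants do not depend on $\nu$. Let $\mu$ be the restriction
of $\mu_f$ to $\D$, and put $H=\sT_f(2)$, so that $\mu(\D)\le2H$. Let $N$ be a
common denominator of $\kappa$ and $s$, and put $\lambda=1+1/(2N)$.

\subsection{Two Auxiliary Measures}
The first measure will give control of growth. Put $\theta_1=\eta\,(G\mu)\,m$.
The Cauchy--Schwarz inequality and the invariance of $m$ give
\[
G\theta_1(0)\le\eta\,\mu(\D)\int(\log|z|)^2dm .
\]
The integral is finite. Fix $\eta>0$ so that $G\theta_1(0)\le\varepsilon H/4$.

The second measure will prevent the area from blowing up at two points. Fix
finitely many dyadic systems in $\C$ such that every disc lies in a square of
comparable size from one of them. Let $\mathcal Q_k$ be the set of their squares
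that have two children of $\mu$-mass at least $2^k$. In a forest, branching nodes
are fewer than leaves. So a set $U$ contains at most $C2^{-k}\mu(U)$ members of
$\mathcal Q_k$. If $Q$ has side $\ell_Q$ and center $c_Q$, it follows that
\[
\sum_{Q\in\mathcal Q_k}\Big(1+\log^+\frac1{\max(\ell_Q,|c_Q|)}\Big)
\le C2^{-k}\Big(\mu(\D)+\int_0^1\mu(\D_{2t})\frac{dt}t\Big)\le C2^{-k}H .
\]
For each $k\ge k_0$ and $Q\in\mathcal Q_k$, put a unit atom at each of the points
\[
c_Q+\ell_Q\Big(\zeta+\frac{a+ib}k\Big),\qquad a,b\in\mathbb Z,\quad |a|,|b|\le k^2,
\]
that lies in $\D$. Call the resulting measure $\theta_2$. On average over $\zeta$
in the unit square, each atom contributes at most
$\log^+(1/\max(\ell_Q,|c_Q|))+Ck$ to $G\theta_2(0)$. So a suitable $\zeta$ gives
$G\theta_2(0)\le CH\sum_{k\ge k_0}k^52^{-k}$. Fix $k_0$ so that this is at most
$\varepsilon H/4$.

\subsection{Choice of the Center}
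On $\D$ put
\[
\sigma=\mathfrak n_f+s\mu_W+\theta_1+\theta_2,\qquad \Psi=\kappa G\mu-G\sigma .
\]
Then $dd^c\Psi=\sigma-\kappa\mu$, and $\Psi(0)\ge\varepsilon H/2$ by
\eqref{viol}. Let $\rho(z)$ be the largest $t\le1/2$ with
$\mu(\varphi_z(\D_t))\le1/2$. This function is $1$-Lipschitz for the
pseudo-hyperbolic distance.

The function $\phi=\Psi-\lambda\log\rho$ is upper semicontinuous, and it is at
most $\lambda\log2+o(1)$ near $\partial\D$. So it attains its maximum, which tends
to infinity with $\nu$. Take any point where $\phi\ge\max\phi-O(1)$. Move it to
$0$ by an automorphism of $\D$, and transport all the data. Write
$\rho_\nu=\rho(0)$ and $\sT(r)=\sN(r,\mu)$ in the new coordinate. Then
\begin{equation}\label{max}
\Psi(z)-\Psi(0)\le\lambda\log\frac{\rho(z)}{\rho_\nu}+O(1)
\le\lambda\log\Big(1+\frac{|z|}{\rho_\nu}\Big)+O(1).
\end{equation}
By Jensen's formula, for $r<1$,
\begin{equation}\label{all}
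\sN(r,\sigma)\le\kappa\,\sT(r)+\lambda\log(1+r/\rho_\nu)+O(1).
\end{equation}

The definition of $\rho_\nu$ gives $\log(1+r/\rho_\nu)\le2\sT(r)+O(1)$. Hence
$\phi(0)\le(\kappa+2\lambda)\sT(1)+O(1)$, and so $\sT(1)\to\infty$. Since
$\mean_tG\mu=\sT(1)-\sT(t)$, we have $\sN(r,\theta_1)\ge cr^2(\sT(1)-\sT(r))$ with
$c>0$. Then \eqref{all} yields
\begin{equation}\label{growth}
\sT(r)\ge c'r^2\,\sT(1)-O(1)\qquad(0<r<1)
\end{equation}
with $c'>0$. By (C1), this forces $\rho_\nu\to0$.

\subsection{Passage to the Limit}
Rescale by $z\mapsto\rho_\nu z$, and write $\mu_\nu$, $\sigma_\nu$ and $\psi_\nu$
for the rescaled $\mu$, $\sigma$ and $\Psi-\Psi(0)$. The new coordinate is
asymptotically an affine function of the original one. We have $\mu_\nu(\D)=1/2$.
By (C1) and \eqref{all}, the masses $\sigma_\nu(\D_{1/2})$ are bounded. After
extraction there is a closed set $\Sigma$ off which the $\mu_\nu$ are locally
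bounded, and such that every neighborhood of a point of $\Sigma$ has mass tending
to infinity.

\emph{The set $\Sigma$ has at most one point.} Suppose it has two. Measured in the
new coordinate, some dyadic square of bounded size contains neighborhoods of both.
At a fixed smaller size it has two distinct descendants whose masses tend to
infinity. For every $k$ and all large $\nu$, their smallest common ancestor
belongs to $\mathcal Q_k$. Its side is bounded above and below and its center is
bounded, independently of $k$. For large $k$ it therefore contributes at least
$ck^2$ atoms to $\D_{1/2}$. This contradicts the bound on $\sigma_\nu(\D_{1/2})$.

By (C2), the rescaled maps converge on $U=\C\setminus\Sigma$ to a map $g$, off the
bubble points. Let $\mathcal B$ consist of $\Sigma$ and the bubble points; it does
not meet $\D$. With the lifts of (C2), the functions
$\psi_\nu+\kappa\log\|x_\nu\|$ are subharmonic. They are locally bounded above by
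\eqref{max}, and bounded at $0$. As $U$ is connected, we may assume
$\psi_\nu\to\psi$ in $L^1_{\rm loc}(U)$. So the $\sigma_\nu$ are locally bounded
on $U$. If $s>0$, then (C2) also gives a limit $W$.

Every neighborhood of a point $p\in\mathcal B$ eventually has area greater than
$1/2$. Thus $\rho(\rho_\nu z)/\rho_\nu\le|z-p|+o(1)$, and \eqref{max} gives
\begin{equation}\label{psi}
\psi\le\lambda\log(1+|z|)+C,\qquad
\psi\le\lambda\log|z-p|+C\quad(p\in\mathcal B).
\end{equation}
In particular, $dd^c\psi$ has an atom of mass at least $\lambda\ge1$ at each
bubble point. At any other point of $g^{-1}(D_I)$, Hurwitz's theorem shows that
$\lim\sigma_\nu$ has an atom of mass at least $1$. Therefore
\begin{equation}\label{ddc}
dd^c\psi\ge\sum_{g(z)\in D_I}\delta_z+s\mu_W-\kappa\mu_g\qquad\text{on }U.
\end{equation}

\emph{The map $g$ is nonconstant.} Suppose it is constant. Since
$\mu_\nu(\D)=1/2$, there is $p\in\mathcal B$ with $|p|=1$. The function
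$\psi-\lambda\log|z-p|$ is subharmonic and bounded above on the complement of a
finite set, so it is constant. By \eqref{psi}, $\mathcal B=\{p\}$. It follows that
$\sigma_\nu\to0$ on $\C\setminus\{p\}$. If $s>0$, then $W_\nu$ converges there
locally uniformly to a constant.

Take a cutoff $\chi$ supported in $\D_3$ and equal to $1$ on $\D_2$. Then
\[
\int\chi\,(d\sigma_\nu-\kappa\,d\mu_\nu)=\int\psi_\nu\,dd^c\chi
\longrightarrow\lambda .
\]
We examine the left side term by term.
\begin{itemize}
\item The measures $\mathfrak n_f$ and $\theta_2$ contribute integers for large
$\nu$, since they eventually have no atom in
$\overline\D_3\setminus\D_2$.
\item The circle means of $G\mu$ decrease with the radius. So
$\theta_1(\D_3)\le C\theta_1(\D_{1/2})\to0$.
\item Choose a linear form $\ell$ that does not vanish at the point $g$. Then
$\int\chi\,d\mu_\nu$ is the number of zeros of $\ell(x_\nu)$ in $\D_2$ plus
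$\int\log(\|x_\nu\|/|\ell(x_\nu)|)\,dd^c\chi$. The last integral tends to $0$. The
same argument applies to $\mu_W$.
\end{itemize}
Hence $\lambda\in\frac1N\mathbb Z$, which is false.

If $\Sigma=\varnothing$, then \eqref{limit} follows from \eqref{psi},
\eqref{ddc} and Jensen's formula. If $\Sigma=\{p\}$, compose $g$, $W$ and $\psi$
with $z\mapsto p+e^z$. The second bound in \eqref{psi} becomes
$\lambda\Re z+C$, whose circle means equal $C$. Again \eqref{limit} follows.

\subsection{The Regular Sequence}
Suppose that the entire curve just obtained is transcendental. Then either
$\Sigma\ne\varnothing$ or $g$ has infinite area. In both cases
$\liminf_\nu\mu_\nu(\D_R)\to\infty$ as $R\to\infty$. For every fixed $r$ this gives
\begin{equation}\label{small}
\log(1/\rho_\nu)=o(\sT(r)).
\end{equation}

We may assume $\psi_\nu\to\psi$ almost everywhere. Choose $z_*\in\D_{1/2}$ where
$\psi_\nu$ has a finite limit, $g'\ne0$ and $g\notin D_I$. At the corresponding
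points $\phi\ge\max\phi-O(1)$ and $\rho\asymp\rho_\nu$. So we may use them as
centers, and \eqref{all}, \eqref{growth} and \eqref{small} still hold.

Fix $k$ with $c'10^k\ge2$. By \eqref{growth}, one of the radii
$r=10^{-1},\dots,10^{-k}$ satisfies $\sT(10r)\le1000\,\sT(r)$. Put
$f^*(z)=f(rz)$. The bound on $\sN_{f^*}(1)$ follows from \eqref{all} and
\eqref{small}.

Choose the lift $x$ of $f^*$ for which $\log\|x\|$ is $\sT_{f^*}(10)$ minus the
Green potential of $\mu_{f^*}$ in $\D_{10}$. Then $\|x(0)\|=1$ and
$\|x\|\le e^{1000\sT(r)}$. By the choice of $z_*$, the numbers $|F_j(x(0))|$,
$j\in I$, are bounded below, and $\|x(0)\wedge x'(0)\|\asymp1/\rho_\nu$. The
spherical derivative of $f^*$ is $O(1/\rho_\nu)$ on a disc of radius comparable to
$\rho_\nu$. So the Green potential has gradient $O(\sT(r)/\rho_\nu)$ at $0$, and
$\|x'(0)\|$ obeys the same bound. By \eqref{small} the sequence is regular.
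Proposition~\ref{loc} is proved.\qed

\section{\bf Varying the Equations}\label{s4}

Put $\mathfrak g=\mathfrak{gl}_{n+1}\oplus\C^q$ and $E=V\oplus\mathfrak g$, with
fixed Hermitian norms. For $x\in\C^{n+1}$ let $\ev_{j,x}\in V^*$ be the form
$(G_1,\dots,G_q)\mapsto G_j(x)$. For a subspace $B\subset V$, define
$\gamma_B\colon E\to V$ as the orthogonal projection to $B$ on $V$, and by
\[
(M,t)\longmapsto\big(t_jF_j(X)-dF_j(X)(MX)\big)_j\qquad\text{on }\mathfrak g .
\]

\begin{pro}[Variation Lemma]\label{var}
There is an absolute constant $C_1$ such that the following holds for
$d\ge\max(C_1,n)$, $\beta>0$ and almost every $F$. Let $f_\nu$ be regular for $D$.
For large $\nu$ there are a rational curve $\hat f=[x]\colon\C\to\P^n$ not
contained in $D$, a subspace $B\subset V$ of codimension at most
$C_1d(\log d)^2/\beta$, and a holomorphic map
$W\colon\C\to{\rm Gr}(n-1+q,E^*)$ such that:
\begin{itemize}
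\item[(i)] $\sT_{\hat f}(1)\ge(1-d^{-3})H_\nu$ and $\sT_{\hat f}(2)\le C_1H_\nu$;
\item[(ii)] $\sN_{\hat f}(1)\le\sN_{f_\nu}(1)+d^{-3}H_\nu$;
\item[(iii)] $\sT_W(1)\le\sN_{f_\nu}(1)+\big(n+1+(2n+1)\beta+d^{-3}\big)H_\nu$;
\item[(iv)] $W(z)$ contains $\ev_{j,x(z)}\circ\gamma_B$ for all $j$ and $z$.
\end{itemize}
\end{pro}

The proof occupies the rest of this section. We may assume $\|F\|\le1$. Put
$\epsilon=d^{-10}$, and let $H$ be a large integer. Here $C$ denotes absolute
constants. A factor $H^{O(1)}$ may depend on everything that stays fixed as
$H\to\infty$.

Consider a member $[x^\circ]$ of a regular sequence with
$\lfloor H_\nu\rfloor=H$, so far along that the term $e^{o(H_\nu)}$ is at most
$e^{\epsilon H}$. Write $y_j^\circ=F_j(x^\circ)$, $y^\circ=\prod y_j^\circ$ and
$\sN^\circ=\sN_{[x^\circ]}(1)$.

\subsection{Classes of Discs}
Put $d_0=1$, $u_0=H^{-1}\log\|x^\circ\|$ and $u_j=H^{-1}\log|y_j^\circ|$. Each
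$u_j$ is subharmonic on $\D_{10}$, at most $Cd_j$, and at least $-1$ at $0$. On
$\D_4$ it is therefore the logarithmic potential of a measure of mass at most
$Cd_j$, plus a harmonic function bounded by $Cd_j$.

Let $h_j\ge u_j$ be the harmonic extension of $u_j$ from the circle of radius
$t=1+2\epsilon$. Then $h_j(0)\le\mean_1u_j+Cd_j\epsilon$. The extension of
$\log|z-w|$ from this circle is at least $\log(t-|z|)$. Hence
$-Cd_j\log d\le h_j\le Cd_j$ on $\D_{1+3\epsilon/2}$. By Montel's theorem, there
is a finite list of polynomials, independent of $H$, containing some $p_j$ with
\begin{equation}\label{prof}
\max(u_j,-Cd_j\log d)\le\Re p_j\ \text{ on }\overline\D_{1+\epsilon},\qquad
\Re p_j(0)\le\mean_1u_j+Cd_j\epsilon .
\end{equation}

Let $R^\circ$ be the monic polynomial that vanishes to order $e-1$ at each zero of
$y^\circ$ in $\D$ of order $e$, and nowhere else. Put $r=\deg R^\circ$ and
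$b=\lfloor-\log|R^\circ(0)|\rfloor$. Both lie between $0$ and $CdH$. Jensen's
formula and \eqref{prof} give
\begin{equation}\label{class}
\Re p_0(0)\le1+C\epsilon,\qquad
H\sum_{j\ge1}\Re p_j(0)-b\le\sN^\circ+Cd\epsilon H .
\end{equation}
We call $(r,b,p_0,\dots,p_q)$ the \emph{class} of the disc. For each $H$ there are
$H^{O(1)}$ classes. Fix one.

\subsection{A Variety of Polynomial Discs}
Put $k=d^{20}H$ and $k_j=\lceil C_2d_j(\log d)H\rceil$, where $C_2$ is a large
absolute constant. Consider the affine space of tuples $(F,x,R,w_1,\dots,w_q)$.
Here $x$ is an $(n+1)$-tuple of polynomials of degree at most $k$, the polynomial
$R$ is monic of degree $r$, and $\deg w_j<k_j$. Write $y_j=F_j(x)$ and
$y=\prod y_j$. Let $\mathcal M$ be the algebraic set defined by
\[
w_j\equiv y_j\bmod z^{k_j}\quad(1\le j\le q),\qquad R\mid y,\qquad R\mid y' .
\]

\begin{lem}\label{deg}
The degrees of the irreducible components of $\mathcal M$ have sum at most
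$\exp(Cd(\log d)^2H)$.
\end{lem}

\begin{proof}
Let $\varrho_0,\varrho_1$ be the remainders of $y,y'$ modulo $R$. Let $\Gamma$ be
the graph of the polynomial map $(F,x,R)\mapsto(w,\varrho_0,\varrho_1)$. Then
$\mathcal M$ is a linear section of $\Gamma$. By the refined B\'ezout theorem
\cite[\S12.3]{Fulton}, it suffices to bound $\deg\Gamma$.

Introduce the quotients $v_0,v_1$, of degree at most $dk-r$, as a second group of
unknowns. A generic linear section of $\Gamma$ of dimension zero then corresponds
to the solutions of a square system. Besides linear equations, this system has
$\sum k_j$ equations of bidegree at most $(d+1,0)$. It also has the $2dk+2$
equations $y=Rv_0+\varrho_0$, $y'=Rv_1+\varrho_1$, of bidegree at most $(2d,1)$.
The second group has $2dk+2-2r$ unknowns. The bihomogeneous B\'ezout bound for
isolated solutions gives
\[
\deg\Gamma\le(d+1)^{\sum k_j}\binom{2dk+2}{2r}(2d)^{2r}.
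\]
Since $r\le CdH$, the last two factors are at most $\exp(Cd(\log d)H)$.
\end{proof}

Let $\|\cdot\|_t$ be the $L^2$ mean norm on $|z|=t$. Take $R-z^r$ as the
coordinate for $R$. We use the Hermitian norm whose square is the sum of the
squares of
\begin{gather*}
\|F\|,\quad\|x(0)\|,\quad e^{-\epsilon H}\|x'(0)\|,\quad e^{-1001H}\|x\|_3,\quad
\|e^{-Hp_0}x\|_{1+\epsilon},\\
\|e^{-Hp_j}w_j\|_{1+\epsilon}\ \ (1\le j\le q),\quad e^b|R(0)|,\quad
2^{-r}\|R-z^r\|_1 .
\end{gather*}
If $r=0$, then $R=1$ and $b=0$, and the last two terms are omitted.

Let $\mathbb B$ be the ball of radius $H^2+H$ about the origin. At a point of
$\mathcal M\cap\mathbb B$ we have $|y_j|\le H^{O(1)}e^{1001d_jH}$ on $\D_{5/2}$.
So $|y_j-w_j|\le H^{O(1)}e^{1001d_jH}2^{-k_j}$ on $\D_{1+\epsilon}$. By
\eqref{prof} this is at most $e^{H\Re p_j}$, once $C_2$ is large. Cauchy's
estimates now give, on $\overline\D$,
\begin{equation}\label{bounds}
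\|x\|,\ \|x'\|,\ \|\dot x\|\le H^{O(1)}e^{H\Re p_0},\qquad
|y_j|,\ |y_j'|,\ |\dot y_j|\le H^{O(1)}e^{H\Re p_j}.
\end{equation}
A dot denotes the derivative along a unit tangent vector of $\mathcal M$; the
tail of $\dot y_j$ is estimated like that of $y_j$.

Define the plurisubharmonic function
\[
\Phi=\|x(0)\wedge x'(0)\|\cdot\prod_j|y_j(0)|\cdot\exp\big(\mean_1\log\|x\|\big).
\]
On $\mathcal M\cap\mathbb B$, up to factors $H^{O(1)}$, the first factor is at
most $e^{\epsilon H}$, each $|y_j(0)|$ is at most $1$, and the last factor is at
most $e^{(1+C\epsilon)H}$.

\begin{lem}\label{ref}
For an absolute constant $C_3$, put $\Phi_0=e^{(1-C_3d\epsilon)H}$. If $F$ has a
disc in the given class, then $\mathcal M$ has a point over $F$, of norm at most
$H$, at which $\Phi\ge2\Phi_0$ and $x$ has no zero on $\P^1$ as a tuple of forms
of degree $k$.
\end{lem}

\begin{proof}
Take $R=R^\circ$, and let $x$ be the interpolating tuple with
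$x\equiv x^\circ\bmod R^2z^{k+1-2r}$. Then $y\equiv y^\circ\bmod R^2$, so $R$
divides $y$ and $y'$. Hermite's formula on $|z|=9$ gives
$\|x-x^\circ\|<e^{-k/2}$ on $\overline\D_3$. The tuple $x$ does not vanish at the
roots of $R$. Adding a small generic multiple of $R^2$ therefore removes all
zeros on $\P^1$. By \eqref{prof} and the tail estimate above, the resulting point
has bounded norm.

The functions $u_0$ and $H^{-1}\log\|x\|$ have $L^2$ norm at most $C$ on the unit
circle. Also $\|x\|\ge\|x^\circ\|/2$ off a subset of the circle of measure at most
$Cd^{-40}$. So $\mean_1\log\|x\|\ge(1-C\epsilon)H$. Each of the other $q+1$
factors of $\Phi$ is at least $\frac12e^{-\epsilon H}$.
\end{proof}

\subsection{The Coarea Argument}
Let $\mathcal M'$ be a component of $\mathcal M$ that contains a point given by
Lemma~\ref{ref}. It has a dense Zariski open subset $\mathcal M^\circ$ of smooth
points with the following properties. The tuple $x$ has no zero. The
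multiplicities of the roots of $R$, and the orders of the $y_j$ at these roots,
are locally constant.

Let $\pi\colon\mathcal M'\to V$ be the projection. If it is not dominant, its
image is null. Otherwise put $v=\dim V$ and $a=\dim\mathcal M'-v$. Off a null set
of $F$, the fiber of $\pi$ has pure dimension $a$ and $\mathcal M^\circ$ is dense
in it. The singular values $s_1,\dots,s_v$ of $d\pi$ are at most $1$. Put
$\mathcal J=\prod s_i^2$ and $\mathcal E=C_4d(\log d)^2$. Call a point of
$\mathcal M^\circ\cap\mathbb B$ \emph{good} if $\Phi>\Phi_0$ and
$\mathcal J\ge e^{-\mathcal EH}$ there.

Let ${\rm vol}_a(t)$ be the volume of a ball of radius $t$ in $\C^a$. Suppose that
the fiber over $F$ contains a point given by Lemma~\ref{ref}. The function
$(\Phi-\Phi_0)^+$ is nonnegative and plurisubharmonic. By Lelong's mean value
inequality on analytic sets \cite[Ch.~III]{Demailly},
\[
\int_{\pi^{-1}(F)\cap\mathbb B}(\Phi-\Phi_0)^+\ge\Phi_0\,{\rm vol}_a(H^2).
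\]
If this fiber has no good point, the whole integral comes from the set
$\{\mathcal J<e^{-\mathcal EH}\}$. By the coarea formula, such $F$ lie in a set of
measure at most
\[
e^{-\mathcal EH}\,\frac{\sup_{\mathcal M\cap\mathbb B}\Phi}{\Phi_0}\,
\frac{{\rm vol}(\mathcal M'\cap\mathbb B)}{{\rm vol}_a(H^2)}
\le e^{-\mathcal EH}e^{Cd\epsilon H}H^{O(1)}\deg\mathcal M' .
\]
Here we used ${\rm vol}(\mathcal M'\cap\mathbb B)\le
\deg\mathcal M'\cdot{\rm vol}_{a+v}(H^2+H)$. Since $a=O(H)$, the factor
$(1+1/H)^{2(a+v)}$ is bounded.

Sum over components and classes. By Lemma~\ref{deg}, the total is at most
$e^{-H}$ if the absolute constant $C_4$ is large. The Borel--Cantelli lemma gives
the following. For almost every $F$ and all large $H$, whenever $F$ has a disc in
some class, there is a good point over $F$ in that class.

Fix such a point, and put $\hat f=[x]$. As $\Phi>\Phi_0$, every factor of $\Phi$
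is within $e^{Cd\epsilon H}$ of its upper bound. In particular,
\begin{equation}\label{center}
\|x(0)\|,\ \|x(0)\wedge x'(0)\|,\ |y_j(0)|\ge e^{-Cd\epsilon H},\qquad
\mean_1\log\|x\|\ge(1-Cd\epsilon)H .
\end{equation}
Since $x$ has no zero, Jensen's formula gives (i).

Let $(R)$ be the zero divisor of $R$. As $R$ is monic,
\begin{equation}\label{ram}
\sN(1,(R))\ge-\log|R(0)|\ge b-O(\log H).
\end{equation}
At a root of $R$, the order of $y$ exceeds that of $R$. Hence
$\sN_{\hat f}(1)\le\sN(1,(y))-\sN(1,(R))$. Now \eqref{bounds}, \eqref{center},
\eqref{ram} and \eqref{class} give (ii), with error $Cd^2\epsilon H$.

\subsection{The Determinant}
At most $\mathcal E/(2\beta)$ of the $s_i$ are smaller than $e^{-\beta H}$. The
other singular directions span a subspace $B\subset V$ with a linear lift
$B\to T\mathcal M'$ of norm at most $e^{\beta H}$.

To each $e\in E$ we attach linearly a column $(\dot x_e,\dot y_e)$ of polynomials,
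with $n+1+q$ entries. For $e\in V$, use the lift of $\gamma_B(e)$. For
$e=(M,t)\in\mathfrak g$, put $\dot x_e=Mx$ and $\dot y_{e,j}=t_jy_j$. In both cases
\begin{equation}\label{rel}
\dot y_{e,j}-dF_j(x)\,\dot x_e=\ev_{j,x}(\gamma_B(e)).
\end{equation}
The left side of \eqref{rel} vanishes on the two further columns
$\xi_0=(x,(d_jy_j)_j)$ and $\xi_1=(x',(y_j')_j)$. Define
$\Omega(z)\in\bigwedge^{n-1+q}E^*$ by
\[
\Omega(e_1,\dots,e_{n-1+q})=\det\big(\xi_0,\ \xi_1,\
(\dot x_{e_1},\dot y_{e_1}),\ \dots,\ (\dot x_{e_{n-1+q}},\dot y_{e_{n-1+q}})\big).
\]
Where it is nonzero, $\Omega(z)$ is the Pl\"ucker vector of the space $W(z)$ of
forms $e\mapsto\vartheta(\dot x_e,\dot y_e)$, with $\vartheta$ linear and
vanishing on $\xi_0,\xi_1$. So \eqref{rel} gives (iv). It remains to make three
estimates.

\emph{At the center.} Use the $q$ directions $t_j$, and $n-1$ matrices that send
$x(0)$ to vectors orthogonal to $x(0)$, to $x'(0)$ and to each other. By
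\eqref{center},
\[
\|\Omega(0)\|\ge H^{-O(1)}\|x(0)\wedge x'(0)\|\,\|x(0)\|^{n-1}\prod_j|y_j(0)|
\ge e^{-Cd^2\epsilon H}.
\]

\emph{At a root $\alpha$ of $R$.} Near our point of $\mathcal M^\circ$, the root
$\alpha$ moves holomorphically and $y_j$ has constant order $o_j$ at $\alpha$. So
$\dot y_{e,j}+\dot\alpha_ey_j'$ vanishes to order at least $o_j$, where
$\dot\alpha_e=0$ for $e\in\mathfrak g$. Add $\dot\alpha_e\xi_1$ to the column of
$e$. The row of $y_j$ is then divisible by $(z-\alpha)^{o_j}$, except for its
entry in $\xi_1$, which loses at most one order. Thus $\Omega$ vanishes to order
at least $\sum o_j-1$. Hence $R$ divides $\Omega$.

\emph{On the unit circle.} No $n+1$ components of $D$ meet. So at each point all
but at most $n$ indices $j$ satisfy $|y_j|\ge c(F)\|x\|^{d_j}$, with $c(F)>0$. For
these $j$, use \eqref{rel} to replace the row of $y_j$ by
$(0,0,\ev_{j,x}\circ\gamma_B)$. By \eqref{bounds}, this row has norm at most
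$H^{O(1)}e^{H\Re p_j}$. At most $2n+1$ rows remain. They obey \eqref{bounds} with
an extra factor $e^{\beta H}$. Therefore
\[
\log\|\Omega\|\le H\Big((n+1)\Re p_0+\sum_{j\ge1}\Re p_j+(2n+1)\beta\Big)+O(\log H).
\]

Jensen's formula gives
$\sT_W(1)\le\mean_1\log\|\Omega\|-\log\|\Omega(0)\|-\sN(1,(R))$. Together with
\eqref{class} and \eqref{ram}, this proves (iii), with error $Cd^2\epsilon H$. For
large $d$ all the errors are less than $d^{-3}H$.\qed

\section{\bf A Lower Bound from Wronskians}\label{s5}

Let $\mathcal K$ be the field of meromorphic functions on $\C$. A holomorphic map
$W$ from $\C$ to a Grassmannian of a vector space $A$ is the same as a subspace of
$A\otimes\mathcal K$. We use two standard facts, valid up to $O(1)$.
\begin{itemize}
\item[(H1)] If $A'\subset A$ is a constant subspace, then
$T_{W\cap A'}+T_{W/(W\cap A')}\le T_W$. Indeed, the tensor product of the two
Pl\"ucker vectors is a nonzero linear projection of that of $W$. In particular,
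constant linear maps do not increase the order function.
\item[(H2)] For nonzero polynomials with coefficients in $\mathcal K$, the order
function of the coefficient vector is additive under multiplication (Gauss's
lemma).
\end{itemize}

\begin{pro}\label{low}
Let $g=[x]$ be a nonconstant entire curve with Zariski closure $Y$, and let
$B\subset V$ have codimension at most $c$. Suppose that
$W\subset B^*\otimes\mathcal K$ has dimension at most $n-1+q$ and contains
$\ev_{j,x}|_B$ for all $j$. Then
\[
T_W(r)\ge(d-n+1-c)\,T_g(r)-O(1).
\]
If $\dim Y\ge2$, the same holds with $\sqrt{2qc}$ in place of $c$.
\end{pro}

\begin{proof}
The preimage $\widetilde W\subset V^*\otimes\mathcal K$ of $W$ has the same order
function as $W$. It contains $U=B^\perp$ and all $\ev_{j,x}$. Filter $V^*$ by the
partial sums of the $V_{d_j}^*$. Let $U_j$ and $W_j$ be the graded pieces of $U$
and $\widetilde W$. Put $c_j=\dim U_j$ and $l_j=\dim W_j-c_j$. Then $W_j$ contains
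$U_j$ and $\ev_{j,x}$, and by (H1)
\[
\sum c_j\le c,\qquad\sum l_j\le n-1+q,\qquad\sum T_{W_j}\le T_W+O(1).
\]
Let $m_j$ be the least degree in which the Hilbert function of $Y$ exceeds $c_j$.
We claim that
\begin{equation}\label{one}
T_{W_j}\ge(d_j-m_j-l_j+1)\,T_g-O(1).
\end{equation}

This is trivial if $m_j>d_j$, so assume $m_j\le d_j$. Identify $V_{d_j}^*$ with
the forms of degree $d_j$ in new variables $\tau_0,\dots,\tau_n$, so that
$\ev_{j,x}=L^{d_j}$ with $L=\sum x_i\tau_i$. Each $Q\in V_{m_j}\otimes\C[\tau]$
defines an operator $Q(\tau,\partial_\tau)$, with coefficients written on the
left. Annihilating $U_j$ imposes at most $c_j$ linear conditions on $Q$ over
$\C(\tau)$. By the choice of $m_j$, some solution does not vanish identically on
$Y$. After clearing denominators, we have an operator that kills $U_j$ and sends
$L^{d_j}$ to a nonzero constant times $Q(\tau,x)L^{d_j-m_j}\ne0$.

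Let $W'\subset\mathcal K[\tau]$ be the image of $W_j$ under this operator. Its
dimension $l$ satisfies $1\le l\le l_j$. Choose a basis that starts with
$Q(\tau,x)L^{d_j-m_j}$. Some generalized Wronskian of this basis, with
$\tau$-derivatives of order at most $l-1$, is nonzero. Its coefficients are linear
in the Pl\"ucker coordinates of $W'$. It is divisible by $L^{d_j-m_j-l+1}$ when
this exponent is positive. So (H1) and (H2) give \eqref{one}.

Summing \eqref{one} gives $T_W\ge(d-n+1-\sum m_j)T_g-O(1)$. The Hilbert function
of $Y$ in degree $t$ is at least $t+1$, so $m_j\le c_j$. If $\dim Y\ge2$, it is at
least $\binom{t+2}2$. Then $m_j\le\sqrt{2c_j}$, and $\sum m_j\le\sqrt{2qc}$.
\end{proof}

\section{\bf Proof of the Main Theorem}\label{s6}

We prove Theorem~\ref{config}. In case (a) put $\beta=(qd/n^2)^{1/3}\log d$, and
in case (b) put $\beta=\sqrt{d/n}\,\log d$. Let $c=C_1d(\log d)^2/\beta$. Put
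$c'=\sqrt{2qc}$ in case (a) and $c'=c$ in case (b). Then
\[
\Lambda=(2n+1)\beta+c'+C_1+10
\]
is at most an absolute constant times $(nqd)^{1/3}\log d$ in case (a), and times
$\sqrt{nd}\log d$ in case (b), provided $d\ge2$. For $d=1$ there is nothing to
prove.

Take $F$ outside the null sets of Proposition~\ref{var} for all the $D_I$ to which
it applies. Rational curves are covered by Lemma~\ref{curves}. By
Proposition~\ref{global}, it therefore suffices to show that
$\kappa^*\ge d-d_*-2n-\Lambda$. Suppose not, and choose a rational number $\kappa$
with
\begin{equation}\label{choice}
\kappa^*<\kappa<\min\big(\kappa^*+1/d,\ d-d_*-2n-\Lambda\big).
\end{equation}

\smallskip\noindent\textbf{Step 1: a regular sequence.}
Inequality \eqref{L} fails for $\kappa$. After rescaling, this gives discs that
satisfy \eqref{viol} with $s=0$. Let $g_0$ and $I$ be the curve and the index set
given by Proposition~\ref{loc}. The curve $g_0$ lies in every $D_j$ with
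$j\notin I$, so $d_I\ge d-d_*$. If $g_0$ were rational, \eqref{limit} and
Lemma~\ref{curves} would give $d_I-2n\le\kappa+2$, contrary to \eqref{choice}. So
there is a sequence, regular for $D_I$, with $\sN(1)\le(\kappa+o(1))\sT(1)$.

\smallskip\noindent\textbf{Step 2: variation.}
By \eqref{choice}, $d_I\ge\max(C_1,n)$. Apply Proposition~\ref{var} to $D_I$, and
put $\kappa_1=\lceil\kappa+n+2+(2n+1)\beta\rceil$. Note that $\kappa_1\le d_I$. We
obtain $\hat f_\nu$, $W_\nu$, and subspaces $B_\nu$ of codimension at most $c$,
such that $\sT_{\hat f_\nu}(2)=O(\sT_{\hat f_\nu}(1))$,
$\sT_{\hat f_\nu}(1)\to\infty$, and
\begin{equation}\label{hat}
\sN_{\hat f_\nu}(1)\le(\kappa+1/d_I)\,\sT_{\hat f_\nu}(1),\qquad
\sT_{W_\nu}(1)\le\kappa_1\sT_{\hat f_\nu}(1).
\end{equation}
We may assume $B_\nu\to B$. Condition (iv) then passes to any limit $(g,W)$ given
by Proposition~\ref{loc}. Restrict the forms in $W$ to $B$. By (H1) and
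Proposition~\ref{low},
\begin{equation}\label{lower}
T_W\ge(d_I-n+1-c')\,T_g-O(1).
\end{equation}
This always holds in case (b). In case (a) it holds if $g$ lies in no algebraic
curve.

\smallskip\noindent\textbf{Step 3, case (b).}
Apply Proposition~\ref{loc} to $(\hat f_\nu,W_\nu)$, with the empty divisor, with
$s=1$, and with $\kappa_1+1$ in place of $\kappa$. Since
$\log r\le(1+o(1))T_g(r)$, the limit satisfies
\begin{equation}\label{upper}
T_W\le(\kappa_1+3+o(1))\,T_g .
\end{equation}

\smallskip\noindent\textbf{Step 3, case (a).}
Here $D_I=D$. Apply Proposition~\ref{loc} to $(\hat f_\nu,W_\nu)$, with the
divisor $D$, with $s=1/d$, and with $\kappa'=\kappa+(\kappa_1+2)/d$ in place of
$\kappa$. By \eqref{hat}, the left side of \eqref{viol} is at least
$\sT_{\hat f_\nu}(1)/d$. The limit $g$ lies in no component of $D$, because
$d_*=0$. It satisfies
\[
N_g^{[1]}(r,D)+\tfrac1d\,T_W(r)\le\kappa'\,T_g(r)+2\log r+O(1).
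\]
We have $\kappa'+2\le\kappa+4<d-2n$. So by Lemma~\ref{curves}, $g$ lies in no
algebraic curve. In particular $g$ is transcendental, and
Proposition~\ref{global} gives
$N_g^{[1]}(r,D)\ge(\kappa^*-o(1))T_g(r)\ \parallel$. Since
$\kappa'-\kappa^*\le(\kappa_1+3)/d$, we obtain \eqref{upper} outside a set of
radii of finite measure.

\smallskip\noindent\textbf{Conclusion.}
In both cases \eqref{lower} and \eqref{upper} give $d_I-n+1-c'\le\kappa_1+3$.
Hence
\[
\kappa\ge d-d_*-2n-(2n+1)\beta-c'-5,
\]
which contradicts \eqref{choice}. This proves Theorem~\ref{config}, and with it
Theorem~\ref{main}.\qed

\end{document}
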